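\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,esint}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title[Gradient estimates without ellipticity]{Gradient continuity and potential estimates for $p$-Laplace type equations without ellipticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $p$-Laplace type equations with measure data in which the Euclidean norm is replaced by an arbitrary norm, possibly neither smooth nor strictly convex. For all $p>1$ we bound the gradient pointwise by a nonlinear potential of the measure. In particular, $p$-harmonic functions are locally Lipschitz in every finite-dimensional normed space. For the orthotropic equation $\sum_i\partial_i(|\partial_iu|^{p-2}\partial_iu)=0$ with $p\ge2$, we prove $C^{1,\alpha}$ regularity in every dimension. This extends to bounded solutions with different exponents $p_i\geq2$, and yields gradient continuity for measure data. We also show that the Riesz potential estimate and the nonlinear Stein theorem fail for the orthotropic equation when $p>2$.
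\end{abstract}

\maketitle

\section{Introduction and main results}
The subject of this paper is the equation
\begin{equation}\label{main}
-\Div\big(D_\xi F(x,\nabla u)\big)=\mu\quad\mbox{in }\Omega,\qquad F(x,\xi)=\tfrac1pH(x,\xi)^p,
\end{equation}
where $\Omega\subset\R^n$ is a domain, $n\ge2$, $p>1$, $\mu$ is a signed Radon measure, and each $H(x,\cdot)$ is a norm. The norms need not be differentiable. Accordingly, $u\in W^{1,p}_{\rm loc}(\Omega)$ is called a weak solution if $-\Div\sigma=\mu$ in distributions for a measurable field $\sigma$ with $\sigma(x)\in\partial_\xi F(x,\nabla u(x))$ a.e. We shall estimate $\nabla u$ by the potentials
\[
{\bf P}^R_\gamma(|\mu|)(x)=\int_0^R\Big(\frac{|\mu|(B_t(x))}{t^{n-1}}\Big)^\gamma\frac{dt}{t}.
\]
The choice $\gamma=1$ gives the Riesz potential ${\bf I}_1^R$, and $\gamma=1/(p-1)$ gives the Wolff potential ${\bf W}^R_{1/p,p}$.

For equations modeled on the Euclidean norm, gradient potential estimates originate with Mingione \cite{M} and Duzaar and Mingione \cite{DM1,DM2}. Kuusi and Mingione \cite{KM1} obtained the Riesz potential bound for $p\ge2$, and in \cite{KM2} they proved that $\mu\in L^{n,1}$ makes $\nabla u$ continuous. The remaining singular range was covered by Nguyen and Phuc \cite{NP1,NP2} and by Dong and Zhu \cite{DZ}. Xu and Zhao \cite{XZ}, whose paper is our starting point, allowed coefficients of Dini mean oscillation; see \cite{LZ} for Orlicz growth. Written for \eqref{main}, the structure condition behind all this work is
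\begin{equation}\label{ell}
c|\xi|^{p-2}I\le D^2_\xi F(x,\xi)\le C|\xi|^{p-2}I.
\end{equation}
It supplies the $C^{1,\alpha}$ estimate for the homogeneous equation on which the proofs are built. Estimates for $u$ itself do not require \eqref{ell}; see \cite{KiM,Ba}. We ask what can be said about the gradient without it.

The best known equation violating \eqref{ell} is the orthotropic, or pseudo-$p$-Laplace, equation. It corresponds to the $\ell^p$ norm and is the case $p_1=\dots=p_n=p$ of
\begin{equation}\label{ortho}
\sum_{i=1}^n\partial_i\big(|\partial_iu|^{p_i-2}\partial_iu\big)=0,\qquad p_i\ge2.
\end{equation}
It degenerates as soon as one partial derivative vanishes. After early work of Uraltseva and Urdaletova \cite{UU}, Lipschitz regularity for equal exponents was proved by Demengel \cite{De} with bounded continuous data, and by Bousquet, Brasco, Leone and Verde \cite{BBLV} with Sobolev data. Bousquet and Brasco \cite{BB2} showed that, for arbitrary $p_i\ge2$, locally bounded solutions with $\partial_iu\in L^{p_i}_{\rm loc}$ are locally Lipschitz. Boundedness must be assumed there \cite{Gi}. The results on continuity of $\nabla u$ that are known to us are all two-dimensional \cite{BB1,LR,DS}, and the explicit modulus in \cite{LR} is logarithmic. Strict convexity alone cannot settle the matter, because Mooney \cite{Mo} found a strictly convex functional in $\R^4$ with a Lipschitz minimizer that is not $C^1$.

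For a general norm we know of no Lipschitz estimate, even when $\mu=0$. The theorem of Fonseca and Fusco \cite{FF} removes the upper bound in \eqref{ell} but keeps the lower one.

\subsection{Pointwise gradient estimates}
\begin{assumption}\label{ass}
There are $\lambda\ge1$ and a nondecreasing function $\omega$ such that
\[
\lambda^{-1}|\xi|\le H(x,\xi)\le\lambda|\xi|,\qquad |H(x,\xi)-H(y,\xi)|\le\omega(|x-y|)|\xi|.
\]
\end{assumption}

Throughout the paper, $\kappa:=1/(2n+3)$.

\begin{theorem}[Pointwise gradient estimate]\label{thm-pot}
Let $p>1$, let Assumption \ref{ass} hold with $\int_0^1\omega(r)^\kappa\,dr/r<\infty$, and let $u$ be a weak solution of \eqref{main}. There is $C=C(n,p,\lambda,\omega)$ such that
\begin{equation}\label{pot}
|\nabla u(x)|\le C\big[{\bf P}^R_\kappa(|\mu|)(x)\big]^{\frac1{\kappa(p-1)}}+C\fint_{B_R(x)}|\nabla u|\,dy
\end{equation}
whenever $x$ is a Lebesgue point of $\nabla u$, $B_R(x)\subset\Omega$ and $R\le1$.
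\end{theorem}

\begin{corollary}[Lipschitz regularity]\label{cor-lip}
In the setting of Theorem \ref{thm-pot}, $u$ is locally Lipschitz if $\mu\in L^q_{\rm loc}$ for some $q>n$.
\end{corollary}

The loss of the linear potential is unavoidable, and $\kappa$ has the correct order in $n$.

\begin{theorem}[Failure of the Riesz potential estimate]\label{thm-ex}
Estimate \eqref{pot}, with $\gamma$ in place of $\kappa$, is false in each of the following cases:

(i) $H$ is the $\ell^p$ norm, $p>2$, and $\frac{p}{2(p-1)}<\gamma\le1$;

(ii) $H$ is the $\ell^\infty$ norm, $p>1$, and $\frac1n<\gamma\le1$.

\noindent In case (i) there is also a weak solution with $\mu\in L^{n,1}$ that is not locally Lipschitz.
\end{theorem}

\subsection{Gradient continuity}
\begin{theorem}[Gradient H\"older continuity]\label{thm-hol}
Let $n\ge2$ and $p_1,\dots,p_n\ge2$. There is $\alpha\in(0,1)$, depending only on $n$ and the $p_i$, such that every weak solution of \eqref{ortho} in $B_1$ with $|\nabla u|\le L$ satisfies
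\[
[\nabla u]_{C^\alpha(B_{1/2})}\le C(n,p_1,\dots,p_n,L).
\]
\end{theorem}

By Corollary \ref{cor-lip}, all orthotropic $p$-harmonic functions with $p\ge2$ are therefore in $C^{1,\alpha}_{\rm loc}$. By the result of \cite{BB2} quoted above, so are all locally bounded solutions of \eqref{ortho}.

\begin{theorem}[Gradient continuity with measure data]\label{thm-cont}
Let $p\ge2$, let $H(x,\xi)=(\sum_ia_i(x)|\xi_i|^p)^{1/p}$ satisfy Assumption \ref{ass}, and let $u$ be a weak solution of \eqref{main}. There is $\gamma=\gamma(n,p)\in(0,\kappa]$ for which the following hold.

(i) If $\int_0^1\omega(r)^\gamma\,dr/r<\infty$ and ${\bf P}_\gamma^R(|\mu|)\to0$ locally uniformly as $R\to0$, then $\nabla u$ is continuous.

(ii) If $\omega(r)\le Cr^\beta$ and $|\mu|(B_r(x))\le Cr^{n-1+\beta}$ for some $\beta>0$ and all balls in $\Omega$, then $\nabla u$ is locally H\"older continuous.
\end{theorem}

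The method also applies to smooth norms whose curvature vanishes to finite order.

\begin{theorem}[Smooth norms]\label{thm-smooth}
Let $p\ge2$ and let $H=H(\xi)$ be a norm of class $C^4(\R^n\setminus\{0\})$. Suppose that, for some $c>0$ and $q\ge2$,
\[
(DF(\xi)-DF(\xi'))\cdot(\xi-\xi')\ge c|\xi-\xi'|^q\qquad\mbox{when }|\xi|,|\xi'|\le1.
\]
Then weak solutions of \eqref{main} with $\mu=0$ are of class $C^1$.
\end{theorem}

\begin{remark}
We do not determine the best exponent in \eqref{pot}, which lies between $1/(2n+3)$ and $1/n$. Theorem \ref{thm-pot} includes the orthotropic equation with $1<p<2$, but we do not prove gradient continuity in that range. All our estimates are interior.
\end{remark}

Two ideas drive the proofs. First, homogeneity makes every norm elliptic in one direction, that of the flux. Together with the Bochner identity, familiar in Finsler geometry \cite{OS}, this controls the derivative of $F(\nabla u)$ along the flux. One direction suffices for a De Giorgi iteration, because the Sobolev inequality can be replaced by an integration by parts against $u$ minus its local average. Integrating by parts against $u$ itself is a device of Ladyzhenskaya and Uraltseva \cite{LU}.

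Second, in a blow-up limit, the set where the gradient takes a suitable extremal value satisfies a maximum principle. An argument of Bony \cite{Bo} then produces a full line of maximal slope. Such a line forces the limit to be affine, as in the work of Crandall and Evans \cite{CE} on infinity harmonic functions.

Section \ref{sec-pot} contains the proof of Theorem \ref{thm-pot}. Theorems \ref{thm-hol}--\ref{thm-smooth} are proved in Section \ref{sec-cont}, and Theorem \ref{thm-ex} in Section \ref{sec-ex}.

\section{Pointwise estimates of the gradient}\label{sec-pot}
Suprema and oscillations are understood in the essential sense.

\subsection{Auxiliary estimates}
We begin with a standard absorption lemma.

\begin{lemma}\label{lem-abs}
Given $1\le q\le\infty$ and $N\ge0$, there is $\eps>0$ with the following property. If $h\in L^q_{\rm loc}(B_1)$ and
\[
\|h\|_{L^q(B_{\rho/2}(y))}\le\eps\|h\|_{L^q(B_\rho(y))}+K\rho^{-N}\qquad\mbox{for all }B_\rho(y)\Subset B_1,
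\]
then $\|h\|_{L^q(B_{3/4})}\le C(n,N)K$.
\end{lemma}

\begin{proof}
Let $S<\infty$ be the supremum of $\rho^N\|h\|_{L^q(B_{\rho/2}(y))}$ over $B_\rho(y)\subset B_{7/8}$. Cover $B_{\rho/2}(y)$ by $C(n)$ balls of radius $\rho/8$ centered in it, and use the hypothesis on their doubles. This gives $S\le C\eps S+CK$.
\end{proof}

The next lemma is our substitute for ellipticity.

\begin{lemma}\label{lem-DG}
Let $v\in C^1(B_1)$ and let $G\in C^1(\R^n)$ be convex. Set
\[
g=G(\nabla v),\qquad X=DG(\nabla v),\qquad E(k,\rho)=\{g>k\}\cap B_\rho.
\]
Assume that $\Div X=0$ and $|\nabla v|+|g|+|X|\le L$. Let $k_0\in\R$ and $\beta\ge1$. Suppose that for each $k\ge k_0$ and $\delta\in(0,1]$ there is a locally Lipschitz $\psi:B_1\to[0,1]$, equal to $1$ on $\{g\ge k+\delta\}$ and to $0$ on $\{g\le k+\delta/2\}$, such that
\begin{equation}\label{dir}
\int_{B_\rho}|X\cdot\nabla\psi|\le L\delta^{-\beta}s^{-1}|E(k,\rho+s)|\qquad\mbox{for }\tfrac12\le\rho<\rho+s\le1.
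\end{equation}
Then there is $c=c(n,L,\beta)>0$ such that, for $\delta\in(0,1]$,
\[
|E(k_0,1)|\le c\,\delta^{n(\beta+1)+1}\quad\Longrightarrow\quad g\le k_0+\delta\ \mbox{ in }B_{1/2}.
\]
\end{lemma}

\begin{proof}
We may assume $k_0\ge-L$, since otherwise $E(k_0,1)=B_1$. Let $\rho+2s\le1$ and $m=|E(k,\rho+2s)|$, and define $r$ by $|B_r|=8Lm/\delta$. We claim that
\begin{equation}\label{rec}
|E(k+\delta,\rho)|\le C\delta^{-\beta-1}\frac rs\,m.
\end{equation}
This is trivial if $m=0$ or $r>s$. Otherwise put $v_r(x)=\fint_{B_r(x)}v$ for $x\in B_{\rho+s}$. Then $|v-v_r|\le Lr$, and Jensen's inequality gives
\[
G(\nabla v_r)\le k+2Lm/|B_r|=k+\delta/4.
\]
By convexity, $X\cdot\nabla(v-v_r)\ge g-G(\nabla v_r)\ge\delta/4$ wherever $\psi>0$. Let $\zeta$ be a cutoff function between $B_\rho$ and $B_{\rho+s}$. Since $\Div X=0$,
\[
\frac\delta4|E(k+\delta,\rho)|\le\int\psi\zeta\,X\cdot\nabla(v-v_r)=-\int(v-v_r)\,X\cdot\nabla(\psi\zeta)\le Cr\delta^{-\beta}s^{-1}m,
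\]
which is \eqref{rec}. The numbers $m_j=|E(k_0+(1-2^{-j})\delta,\frac12+2^{-j-1})|$ therefore satisfy
\[
m_{j+1}\le C^{j+1}\delta^{-\beta-1-1/n}m_j^{1+1/n}.
\]
Hence $m_j\to0$ if $m_0\le c\,\delta^{n(\beta+1)+1}$.
\end{proof}

We record two consequences of homogeneity. Let $H$ be a norm, $F=H^p/p$, and
\[
\mathcal B(\xi,\xi')=F(\xi)+F(\xi')-2F\big(\tfrac{\xi+\xi'}2\big).
\]
If $\sigma\in\partial F(\xi)$, then $\sigma\cdot\xi=H(\xi)^p$ and $\sigma\cdot\xi'\le H(\xi)^{p-1}H(\xi')$. With the triangle inequality, this reduces the following bound to the scalar case: for $\sigma'\in\partial F(\xi')$,
\begin{equation}\label{mono}
\min\big\{(\sigma-\sigma')\cdot(\xi-\xi'),\ \mathcal B(\xi,\xi')\big\}\ge c(p)\big|H(\xi)^{p/2}-H(\xi')^{p/2}\big|^2.
\end{equation}

Next, let $|\tilde H(x,\xi)-H(\xi)|\le\eps|\xi|$, with both norms comparable to $|\xi|$, and let $\tilde F=\tilde H^p/p$. Suppose that $v$ and $w$ minimize $\int_BF$ and $\int_B\tilde F$, respectively, with the same boundary values. Their $p$-energies are comparable, and minimality gives
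\begin{equation}\label{freeze}
\begin{split}
\int_B\mathcal B(\nabla w,\nabla v)&\le\int_B\big[F(\nabla w)-F(\nabla v)\big]\\
&\le\int_B\big[(F-\tilde F)(x,\nabla w)-(F-\tilde F)(x,\nabla v)\big]\le C\eps\int_B|\nabla w|^p.
\end{split}
\end{equation}

\begin{prop}\label{prop-hom}
Let $H$ be a norm with $\lambda^{-1}|\xi|\le H(\xi)\le\lambda|\xi|$. Let $v$ minimize $\int_{B_1}F(\nabla v)$ for its boundary values, and set $f=F(\nabla v)$. Then
\begin{equation}\label{lip}
\sup_{B_{1/2}}|\nabla v|\le C(n,p,\lambda)\|\nabla v\|_{L^p(B_1)}.
\end{equation}
If $\|\nabla v\|_{L^p(B_1)}\le L$, then for every $k\ge0$,
\begin{equation}\label{level}
\sup_{B_{1/4}}f\le k+C(n,p,\lambda,L)\Big(\int_{B_{1/2}}(f-k)_+^2\Big)^\kappa.
\end{equation}
\end{prop}

\begin{proof}
{\bf Step 1}: Smooth norms. Assume that $H$ is smooth and $D^2(H^2)>0$ away from the origin. Then $v\in C^1$ by \cite{To}, and $v$ is smooth where $\nabla v\ne0$. Only these qualitative facts are used.

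Put $X=DF(\nabla v)$ and $a=D^2F(\nabla v)$. Where $\nabla v\neq0$, we have $\nabla X=aD^2v$, $\nabla f=D^2v\,X$ and $\Div X=0$. Therefore
\[
a\nabla f=(X\cdot\nabla)X,\qquad\Div(a\nabla f)=\tr\big((aD^2v)^2\big)\ge0.
\]
Test the last inequality with $(f-l)_+\zeta^2$, where $l>0$ and $\zeta\in C_c^\infty(B_1)$, and integrate by parts once more along $X$:
\begin{align*}
\int_{\{f>l\}}\zeta^2a\nabla f\cdot\nabla f&\le-\int(f-l)_+\,(X\cdot\nabla)X\cdot\nabla\zeta^2\\
&=\int_{\{f>l\}}\Big[(X\cdot\nabla f)(X\cdot\nabla\zeta^2)+(f-l)\,D^2(\zeta^2)X\cdot X\Big].
\end{align*}
The matrix $a$ no longer appears on the right. On the left we use
\[
a\ge(p-1)H(\nabla v)^{-p}X\otimes X,
\]
which follows from $D^2H\ge0$. If $|\nabla v|\le L$ in $B_1$, Young's inequality gives
\[
\int_{\{f>l\}}\zeta^2(X\cdot\nabla f)^2\le C(n,p,\lambda,L)\int_{\{f>l\}}\big(|\nabla\zeta|^2+|\zeta||D^2\zeta|\big).
\]
Take $l=k+\delta/2$. By the Cauchy--Schwarz inequality, \eqref{dir} holds with $\beta=1$ and $\psi=\min\{1,2(f-l)_+/\delta\}$. After scaling, Lemma \ref{lem-DG} yields the following for every ball $B$ in which $|\nabla v|\le L$, and all $k\ge0$, $\delta\in(0,1]$:
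\begin{equation}\label{DGf}
|\{f>k\}\cap B|\le c\,\delta^{2n+1}|B|\quad\Longrightarrow\quad f\le k+\delta\ \mbox{ in }\tfrac12B.
\end{equation}

Given $B\Subset B_1$ and $\eps>0$, apply \eqref{DGf} to $v/\sup_B|\nabla v|$ with $k=\delta$ small. If its hypothesis fails, Chebyshev's inequality bounds $\sup_B|\nabla v|$ by an average. In either case,
\[
\sup_{\frac12B}|\nabla v|\le\eps\sup_B|\nabla v|+C_\eps\Big(\fint_B|\nabla v|^p\Big)^{1/p}.
\]
Lemma \ref{lem-abs} gives \eqref{lip}.

Let $Y$ be the integral in \eqref{level}. Then $|\{f>k+\delta\}\cap B_{1/2}|\le Y/\delta^2$. So \eqref{DGf} applies at level $k+\delta$ with $\delta=CY^\kappa$, and gives \eqref{level}. If this $\delta$ exceeds $1$, then \eqref{level} follows from \eqref{lip}.

{\bf Step 2}: General norms. Approximate $H$, uniformly on the unit sphere, by norms $H_m$ as in Step 1. Let $v_m$ be the corresponding minimizers with the boundary values of $v$. By \eqref{mono} and \eqref{freeze}, $H_m(\nabla v_m)^{p/2}\to H(\nabla v)^{p/2}$ in $L^2(B_1)$. Thus \eqref{lip} passes to the limit. So does \eqref{level}, by bounded convergence in $B_{1/2}$.
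\end{proof}

\begin{lemma}\label{lem-comp}
Under Assumption \ref{ass}, let $u',u''\in W^{1,p}(B)$ solve \eqref{main} in a ball $B$, with data $\mu',\mu''$ and fields $\sigma',\sigma''$. Suppose that $z=u'-u''\in W^{1,p}_0(B)$. Put $m=|\mu'-\mu''|(B)$ and $\mathcal D=(\sigma'-\sigma'')\cdot\nabla z\geq0$. For every ball $B_r\subset B$,
\begin{equation}\label{comp1}
\int_{B_r}\mathcal D\le m\osc_{B_r}z,\qquad\Big(\fint_{B_r}\mathcal D^{1/4}\Big)^4\le\frac{Cm}{r^{n-1}}\fint_{B_r}|\nabla z|.
\end{equation}
If moreover $\mu''=0$ in $B_r$, then
\begin{equation}\label{comp2}
\Big(\fint_{B_{r/2}}|\nabla u''|^p\Big)^{1/p}+\frac1r\osc_{B_{r/2}}u''\le C\fint_{B_r}|\nabla u'|+C\Big(\frac m{r^{n-1}}\Big)^{\frac1{p-1}}.
\end{equation}
Here $C=C(n,p,\lambda)$.
\end{lemma}

\begin{proof}
Truncate $z$ at the levels $b\pm t$, subtract the constant that restores zero boundary values, and test both equations. This gives
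\[
\int_{\{|z-b|\le t\}}\mathcal D\le2tm\qquad(b\in\R,\ t>0),
\]
and hence the first inequality in \eqref{comp1}. Now let $b$ be the mean of $z$ on $B_r$ and $I=\int_{B_r}|z-b|$. Then
\[
|\{\mathcal D>s\}\cap B_r|\le\inf_{t>0}\big(2tm/s+I/t\big)\le C(mI/s)^{1/2}.
\]
Integration in $s$ and Poincar\'e's inequality give the second.

For \eqref{comp2}, scale so that $r=1$, $\fint_{B_1}|\nabla u'|\le1$ and $m\le1$. In $B_1$, the function $u''$ is a quasiminimizer of the $p$-energy. By \cite[Chapters 6 and 7]{Gu}, for $B_\rho=B_\rho(y)\subset B_1$,
\begin{equation}\label{quasi}
\begin{gathered}
\Big(\fint_{B_{\rho/2}}|\nabla u''|^p\Big)^{1/p}\le C\Big(\fint_{B_\rho}|\nabla u''|^{1/4}\Big)^4,\\
\osc_{B_{2\rho/3}}u''\le C\rho\Big(\fint_{B_\rho}|\nabla u''|^p\Big)^{1/p}.
\end{gathered}
\end{equation}
From \eqref{mono} we have $|\nabla u''|\le C|\nabla u'|+C\mathcal D^{1/p}$. Combining this with \eqref{quasi}, \eqref{comp1} and Young's inequality, we get
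\begin{align*}
\Big(\fint_{B_{\rho/2}}|\nabla u''|^p\Big)^{1/p}&\le C\fint_{B_\rho}|\nabla u'|+C\Big(\rho^{1-n}\fint_{B_\rho}|\nabla z|\Big)^{1/p}\\
&\le\eps\Big(\fint_{B_\rho}|\nabla u''|^p\Big)^{1/p}+C_\eps\rho^{-N}
\end{align*}
with $N=N(n,p)$. Lemma \ref{lem-abs} bounds $\|\nabla u''\|_{L^p(B_{3/4})}$, and \eqref{quasi} then bounds the oscillation.
\end{proof}

\subsection{Proof of Theorem \ref{thm-pot}}\label{sub-proof}
Let $x=0$, and write $H_0=H(0,\cdot)$ and $F_0=F(0,\cdot)$. We replace $R$ by $\min\{R/4,R_0\}$, with $R_0=R_0(n,p,\lambda,\omega)$ small, and set
\[
r_j=4^{-j}R,\qquad\eps_j=r_j^{1-n}|\mu|(B_{2r_j})+\omega(r_j).
\]
The equation is invariant under $(u,\mu)\mapsto(tu,t^{p-1}\mu)$. Comparing sums with integrals, we see that it suffices to prove $|\nabla u(0)|\le C$ under the assumption
\begin{equation}\label{small}
\fint_{B_R}|\nabla u|+\sum_{j\ge0}\eps_j^\kappa\le\eps_*,
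\end{equation}
where $\eps_*=\eps_*(n,p,\lambda)$ is small.

Let $\chi_0=1$. For $j\ge1$, choose $\chi_j\in C_c^\infty(B_{2r_j};[0,1])$ equal to $1$ on $B_{r_j}$. The measure $(1-\chi_j)\mu$ belongs to $W^{-1,p'}(B_R)$. Convex minimization \cite{ET} therefore provides a weak solution $u_j\in u+W_0^{1,p}(B_R)$ with this datum. It solves the homogeneous equation in $B_{r_j}$. Let $v_j$ minimize $\int F_0(\nabla v)$ in $u_j+W^{1,p}_0(B_{r_j/2})$, and define
\[
\Phi_j=\Big(\fint_{B_{r_j/2}}|\nabla u_j|^p\Big)^{1/p},\qquad K_j=\sup_{B_{r_j/8}}F_0(\nabla v_j).
\]
By \eqref{comp2} and \eqref{lip}, $\Phi_0$ and $K_0$ tend to zero with $\eps_*$.

We prove by induction that $\Phi_j\le1$ for all $j$. Suppose that $\Phi_j\le1$. Apply \eqref{comp2} to $u_j,u_{j+1}$ in $B_{r_{j+1}}$, and apply \eqref{quasi} to $u_j$. We obtain $\Phi_{j+1}\le C$, and both functions oscillate by at most $Cr_j$ in $B_{r_j/8}=B_{r_{j+1}/2}$. By \eqref{comp1}, the mean of $\mathcal D$ for this pair over $B_{r_j/8}$ is at most $C\eps_j$.

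Now use \eqref{mono}, the continuity of $H$ in $x$, and \eqref{freeze} for the pairs $u_j,v_j$ and $u_{j+1},v_{j+1}$. It follows that
\begin{equation}\label{chain}
\fint_{B_{r_j/8}}\big|H_0(\nabla w)^{p/2}-H_0(\nabla v_j)^{p/2}\big|^2\le C\eps_j\qquad\mbox{for }w=u_{j+1}\mbox{ and }w=v_{j+1}.
\end{equation}
The first choice of $w$ gives
\begin{equation}\label{Phi}
\Phi_{j+1}^p\le CK_j+C\eps_j.
\end{equation}
By \eqref{lip}, $|\nabla v_{j+1}|\le C$ in $B_{r_{j+1}/4}$. The second choice thus gives
\[
\fint_{B_{r_{j+1}/4}}\big(F_0(\nabla v_{j+1})-K_j\big)_+^2\le C\eps_j.
\]
Applying \eqref{level} in $B_{r_{j+1}/2}$, we conclude that
\[
K_{j+1}\le K_j+C\eps_j^\kappa.
\]
So $\Phi_0,\dots,\Phi_j\le1$ implies $K_j\le K_0+C\eps_*$. For small $\eps_*$, \eqref{Phi} then gives $\Phi_{j+1}\le1$, which closes the induction.

Finally, apply the second inequality in \eqref{comp1} to $u,u_j$ in $B_{r_j/2}$. The means of $|\nabla u|$ on these balls are bounded, since $0$ is a Lebesgue point. Hence $\fint_{B_{r_j/2}}\mathcal D^{1/4}\to0$. Using $|\nabla u|^p\le C|\nabla u_j|^p+C\mathcal D$, we obtain
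\[
|\nabla u(0)|^{p/4}\le\liminf_{j\to\infty}\fint_{B_{r_j/2}}|\nabla u|^{p/4}\le C.
\]
Theorem \ref{thm-pot} is proved. Corollary \ref{cor-lip} follows from H\"older's inequality. \qed

\section{Continuity estimates of the gradient}\label{sec-cont}
\subsection{Auxiliary results}
Let $Q=[-1,1]^n$, $\Lambda\ge1$ and $q\ge2$. Denote by $\mathcal C(\Lambda,q)$ the class of smooth convex functions $F$ on $\R^n$ such that, for $\xi,\xi'\in Q$,
\[
D^2F(\xi)\le\Lambda I,\qquad(DF(\xi)-DF(\xi'))\cdot(\xi-\xi')\ge\Lambda^{-1}|\xi-\xi'|^q.
\]
An \emph{$F$-solution} is a smooth function $v$ with $\nabla v\in Q$ and $\Div DF(\nabla v)=0$.

\begin{lemma}\label{lem-e}
Let $F\in\mathcal C(\Lambda,q)$ and let $v$ be an $F$-solution in $B_r$. There is $c=c(n,\Lambda,q)>0$ such that, for $|e|=1$, $k\in\R$ and $\delta\in(0,1]$,
\[
|\{\partial_ev>k\}\cap B_r|\le c\,\delta^{nq+1}r^n\quad\Longrightarrow\quad\partial_ev\le k+\delta\ \mbox{ in }B_{r/2}.
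\]
\end{lemma}

\begin{proof}
We may take $r=1$ and $k\ge-\sqrt n$. Write $A=DF(\nabla v)$ and $a=D^2F(\nabla v)$. Then $\partial_eA=a\nabla\partial_ev$ is divergence free, and $a^2\le\Lambda a$. Caccioppoli's inequality gives
\[
\int_{\{\partial_ev>k\}}\zeta^2|\partial_eA|^2\le\Lambda\int_{\{\partial_ev>k\}}\zeta^2a\nabla\partial_ev\cdot\nabla\partial_ev\le C\int_{\{\partial_ev>k\}}|\nabla\zeta|^2.
\]
The images under $DF$ of $Q\cap\{e\cdot\xi\ge k+\delta\}$ and $Q\cap\{e\cdot\xi\le k+\delta/2\}$ are at distance at least $c\delta^{q-1}$. Choose $\Theta:\R^n\to[0,1]$, with Lipschitz constant $C\delta^{1-q}$, equal to $1$ on the first image and to $0$ on the second. Then $\psi=\Theta(A)$ satisfies \eqref{dir} with $X=e$ and $\beta=q-1$. Apply Lemma \ref{lem-DG} with $G(\xi)=e\cdot\xi$.
\end{proof}

\begin{lemma}\label{lem-app}
Let $u$ be a weak solution of $\Div DF(\nabla u)=0$ in $B_1$, where $F\in C^1$ and $|\nabla u|\le L$. Let $F_\eps$ be smooth and uniformly convex, with $DF_\eps\to DF$ uniformly on $\overline B_L$. Assume that, on all of $\R^n$,
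\begin{equation}\label{glob}
\begin{gathered}
D^2F_\eps\le\Lambda I,\\
(DF_\eps(\xi)-DF_\eps(\xi'))\cdot(\xi-\xi')\ge\Lambda^{-1}\min\{|\xi-\xi'|^2,|\xi-\xi'|^q\}.
\end{gathered}
\end{equation}
Let $v_\eps$ minimize $\int F_\eps(\nabla v)$ in $u+W_0^{1,2}(B_1)$. Then $v_\eps$ is smooth, $\nabla v_\eps\to\nabla u$ in $L^2$, and $|\partial_iv_\eps|\le2L$ in $B_{3/4}$ for all $i$ and all small $\eps$.
\end{lemma}

\begin{proof}
Smoothness is classical. Testing both equations with $v_\eps-u$ gives, for $d=|\nabla v_\eps-\nabla u|$,
\[
\int\min\{d^2,d^q\}\le o(1)\int d.
\]
Hence $d\to0$ in $L^2$.

For $M\ge1$, the functions $M^{-2}F_\eps(M\,\cdot)$ lie in one fixed class $\mathcal C(\Lambda',q)$. Given $B\Subset B_1$, take $M=1+\sup_B|\nabla v_\eps|$. Apply Lemma \ref{lem-e} to $v_\eps/M$ in the directions $\pm e_i$, with $k=\delta$ small. As in Proposition \ref{prop-hom}, for every $\theta>0$ we get
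\[
\sup_{\frac12B}|\nabla v_\eps|\le\theta M+C_\theta\fint_B|\nabla v_\eps|.
\]
By Lemma \ref{lem-abs}, $\nabla v_\eps$ is locally bounded, uniformly in $\eps$. Since $|\{|\partial_iv_\eps|>3L/2\}|\to0$, a second application of Lemma \ref{lem-e} finishes the proof.
\end{proof}

The following proposition is the main step.

\begin{prop}\label{prop-osc}
Let $F_m\in\mathcal C(\Lambda,q)$ and let $v_m$ be $F_m$-solutions in $B_1$. Assume one of the following.

(a) There are fixed exponents $p_i\ge2$ such that $D^2F_m(\xi)=\operatorname{diag}(a_{m,i}(\xi_i))$ on $Q$, where each $a_{m,i}$ has the form
\begin{equation}\label{family}
t\mapsto\big(c_0^2+(c_1+c_2t)^2\big)^{\frac{p_i-2}2},\qquad c_0,c_2>0,\quad c_0+|c_1|+c_2=1,
\end{equation}
with constants depending on $m$ and $i$.

(b) $F_m\to F$ in $C^1_{\rm loc}(\R^n)$ and in $C^4$ near each point of $Q\setminus\{0\}$, where $F$ coincides near $Q$ with the integrand of Theorem \ref{thm-smooth}.

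\noindent Then $\osc_{B_{\tau_m}}\nabla v_m\to0$, where $\tau_m=m^{-m}$.
\end{prop}

We shall use some elementary properties of a function $a$ of the form \eqref{family}. On $[-1,1]$ it is bounded by $1$ and H\"older continuous, uniformly in $c_0,c_1,c_2$. Let $t_0$ minimize $|c_1+c_2t|$ on $[-1,1]$. Considering $c_2\ge1/4$ and $c_2<1/4$ separately, one finds $a(t)\ge c|t-t_0|^{p_i-2}$. Thus, in case (a), membership in $\mathcal C(\Lambda,q)$ is automatic, with $q=\max p_i$. Also, $a$ is nondecreasing as one moves away from $t_0$, so
\begin{equation}\label{prim}
\Big|\int_{t_0}^ta\Big|\le2a(t)\qquad\mbox{for }|t|\le1.
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop-osc}]
We may pass to subsequences freely. In case (a), we use \eqref{prim} and subtract an affine function from $F_m$ to arrange that $F_m(0)=0$ and
\begin{equation}\label{range}
|\partial_iF_m(\xi)|\le2a_{m,i}(\xi_i)\quad\mbox{on }Q.
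\end{equation}
In both cases, $F_m$ and $DF_m$ are now uniformly bounded on $Q$.

{\bf Step 1}: Choice of scale. The maximum of $F_m(\nabla v_m)$ over $\overline B_r$ is bounded and monotone in $r$. So for some $j\in\{1,\dots,m-1\}$, its values at $r=m^{-j}$ and $r=m^{-j-1}$ differ by at most $\eps_m:=C/m$. Rescale by the smaller radius, preserving gradients, and keep the name $v_m$. We obtain points $x_m\in\overline B_1$ such that
\[
F_m(\nabla v_m)\le F_m(\eta_m)+\eps_m\quad\mbox{in }B_m,\qquad\eta_m:=\nabla v_m(x_m).
\]
It suffices to show that $\nabla v_m-\eta_m\to0$ uniformly in $B_1$. Define
\[
e_m=DF_m(\eta_m),\qquad w_m=v_m-v_m(0)-\eta_m\cdot x,\qquad z_m=\eps_m-e_m\cdot\nabla w_m.
\]
Convexity and the differentiated equation give, in $B_m$,
\begin{equation}\label{z}
z_m\ge c|\nabla w_m|^q,\qquad\mathcal L_mz_m:=\Div\big(D^2F_m(\nabla v_m)\nabla z_m\big)=0.
\end{equation}
We may assume that $x_m\to x_*$, $\eta_m\to\eta$, $e_m\to e$, $D^2F_m(\eta_m)\to\mathbf a$, and that $w_m$ converges locally uniformly to a Lipschitz function $w$ on $\R^n$.

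If $e=0$, then $z_m\to0$ uniformly, and \eqref{z} finishes the proof. Assume from now on that $e\ne0$. Then $e$ lies in the range of $\mathbf a$. In case (a) this follows from \eqref{range}. In case (b) we have $\eta\ne0$, and homogeneity gives $\mathbf a\eta=(p-1)e$.

Let $Z$ be the set of all $x$ for which there are indices $m_k\to\infty$ and points $y_k\to x$ with $z_{m_k}(y_k)\to0$. This set is closed and contains $x_*$. Put
\[
\Gamma=\{(x,w(x)):x\in Z\}\subset\R^{n+1}.
\]

{\bf Step 2}: A maximum principle on $\Gamma$. We claim that if $\Psi\in C^\infty(\R^{n+1})$ and $\Psi|_\Gamma$ has a strict local maximum at $X_0=(x_0,w(x_0))$, then
\begin{equation}\label{claim}
\tr\big(\mathbf aD_x^2\Psi\big)(X_0)\le0.
\end{equation}
Here $D_x^2$ acts on the first $n$ variables.

Suppose not. After adding a constant to $\Psi$, we can find a ball $U$ centered at $x_0$ and numbers $\theta,h>0$ such that
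\[
\tr(\mathbf aD_x^2\Psi)(x,w(x))\ge2\theta\ \mbox{ on }\overline U,\qquad\Psi(X_0)=4h,
\]
and $\Psi(x,w(x))<0$ on $Z\cap\partial U$. Set $b_m(x)=\Psi(x,w_m(x))$. By the definition of $Z$ and compactness, there are $c_*>0$ and a concentric ball $U'\subset U$ such that, for large $m$,
\begin{equation}\label{bdry}
z_m\ge c_*\ \mbox{ on }\partial U\cap\{b_m\ge0\},\qquad b_m\ge3h\ \mbox{ in }U'.
\end{equation}
Below, $s>0$ is small, $m$ is large depending on $s$, and constants are independent of both.

\emph{Case (a).} Write $\mathbf a=\operatorname{diag}(\alpha_i)$ and $a_i=a_{m,i}(\partial_iv_m)$. For $k\ge0$, let
\[
\phi=(b_m-z_m/s-k)_+,\qquad S_k=U\cap\{\phi>0\}.
\]
By \eqref{bdry}, $\phi=0$ on $\partial U$. On $S_k$ we have $z_m\le Cs$. So \eqref{z} and the H\"older continuity of $a_{m,i}$ give
\begin{equation}\label{near}
|\nabla w_m|+\sum_i|a_i-\alpha_i|\le\varrho:=Cs^\nu\quad\mbox{on }S_k,
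\end{equation}
where $\nu>0$ depends only on the $p_i$. Testing $\mathcal L_mz_m=0$ with $\phi$, we find
\[
\sum_i\int_Ua_i(\partial_i\phi)^2=\sum_i\int_Ua_i\,\partial_ib_m\,\partial_i\phi.
\]
Subscripts on $\Psi$ will denote partial derivatives evaluated at $(x,w_m(x))$. For each $i$,
\[
a_i\,\partial_ib_m\,\partial_i\phi\le\alpha_i\Psi_i\,\partial_i\phi+\tfrac12a_i(\partial_i\phi)^2+C\varrho\quad\mbox{on }S_k.
\]
If $\alpha_i=0$, this follows from Young's inequality and $a_i\le\varrho$. If $\alpha_i>0$, it follows from $a_i\ge\alpha_i/2$ and $|a_i\partial_ib_m-\alpha_i\Psi_i|\le C\varrho$. Furthermore, by \eqref{near},
\[
\sum_i\int_U\alpha_i\Psi_i\,\partial_i\phi=-\sum_i\int_U\alpha_i\big(\Psi_{ii}+\Psi_{i,n+1}\partial_iw_m\big)\phi\le-\theta\int_U\phi.
\]
Thus $\theta\int_U\phi\le C\varrho|S_k|$, and so
\[
|S_{k+t}|\le C\varrho\,t^{-1}|S_k|\qquad(k\ge0,\ t>0).
\]
Fix an integer $N$ with $N\nu>nq+1$, and iterate this inequality $N$ times with $t=h/N$. By \eqref{bdry},
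\[
|\{z_m<2hs\}\cap U'|\le|S_h|\le Cs^{N\nu}.
\]
Fix $s$ small enough that Lemma \ref{lem-e} applies in the direction $e_m/|e_m|$ with $\delta=hs/|e_m|$. It shows that $z_m\ge hs$ in $\frac12U'$ for all large $m$. This contradicts $x_0\in Z$.

\emph{Case (b).} Let $a=D^2F_m(\nabla v_m)$ and $\mathcal Q=\tr(D^2v_m\,a\,D^2v_m)$. Then
\[
\mathcal L_m|\nabla w_m|^2=2\mathcal Q,\qquad\mathcal L_m=\tr(aD^2)+\beta\cdot\nabla,
\]
where $\beta_k=\sum_{i,j}\partial_{ijk}F_m(\nabla v_m)\,\partial_{ij}v_m$.

Oleinik's lemma \cite[Lemma 1.7.1]{OR} states that a $C^2$ field $\xi\mapsto M(\xi)$ of nonnegative symmetric matrices locally satisfies $(\tr(\partial_kM\,S))^2\le C\tr(SMS)$ for all symmetric $S$, with $C$ controlled by the $C^2$ norm on a slightly larger set. Hence $|\beta|\le C\sqrt{\mathcal Q}$ wherever $\nabla v_m$ is near $\eta$. Since $\tr(aD^2w_m)=0$, we obtain
\[
\mathcal L_mb_m\ge\theta-C\sqrt{\mathcal Q}
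\]
at the points of $U$ where $|\nabla w_m|$ is sufficiently small.

Fix $K$ such that $\theta-Ct+2Kt^2>0$ for all $t$, and consider
\[
\Phi=b_m+K|\nabla w_m|^2-z_m/s.
\]
On $\overline U\cap\{\Phi\ge0\}$ we have $z_m\le Cs$, and thus $|\nabla w_m|\le Cs^{1/q}$. For small $s$ it follows that $\mathcal L_m\Phi>0$ on this set, and by \eqref{bdry} that $\Phi\le h$ on $\partial U$. But $x_0\in Z$, so $\sup_U\Phi\ge2h$ for infinitely many $m$. For these $m$, $\Phi$ has a positive interior maximum, which is impossible. This proves \eqref{claim}.

{\bf Step 3}: $\Gamma$ contains a line. Let $Y(t)=(x_*+te,w(x_*))$ and $d(t)=\operatorname{dist}(Y(t),\Gamma)$. Fix $t$, let $X_0\in\Gamma$ be nearest to $Y(t)$, and let $\mathbf n\in\R^n$ consist of the first $n$ components of $X_0-Y(t)$. Apply \eqref{claim} to
\[
\Psi(X)=\exp\big(-K|X-Y(t)|^2\big)-|X-X_0|^4.
\]
It gives $2K\,\mathbf a\mathbf n\cdot\mathbf n\le\tr\mathbf a$ for all $K>0$, so $\mathbf a\mathbf n=0$. Since $e$ is in the range of $\mathbf a$, we get $e\cdot\mathbf n=0$. Consequently
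\[
d(t')^2\le d(t)^2+|e|^2(t'-t)^2\qquad\mbox{for all }t,t'.
\]
Thus $d$ is constant, and $d(0)=0$. We have shown that
\begin{equation}\label{line}
w(x_*+te)=w(x_*)\qquad\mbox{for all }t\in\R.
\end{equation}

{\bf Step 4}: Rigidity. By \eqref{z} and weak lower semicontinuity,
\begin{equation}\label{cone}
-\partial_ew\ge c|\nabla w|^q\quad\mbox{a.e. in }\R^n.
\end{equation}
For each $x$, the function $t\mapsto w(x+te)$ is therefore nonincreasing. It is also bounded, by \eqref{line} and the Lipschitz property. So $w(\cdot+te)$ converges locally uniformly to functions $w^\pm$ as $t\to\pm\infty$.

These limits satisfy \eqref{cone} and $\partial_ew^\pm=0$. Hence they are constant, and by \eqref{line} both equal $w(x_*)$. Since $w^+\le w\le w^-$, the function $w$ is constant.

It follows that $\int_{B_2}z_m\to0$, so $\nabla w_m\to0$ in measure on $B_2$ by \eqref{z}. Lemma \ref{lem-e}, applied in the coordinate directions with both signs, makes the convergence uniform in $B_1$.
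\end{proof}

\subsection{Proof of Theorem \ref{thm-hol}}
Proposition \ref{prop-osc}(a) provides $\tau\in(0,1)$, depending only on $n$ and the $p_i$, such that
\begin{equation}\label{half}
|\nabla\tilde v-\nabla\tilde v(0)|\le\tfrac12\quad\mbox{in }(-\tau,\tau)^n
\end{equation}
for every smooth $\tilde v$ on $(-1,1)^n$ with $\nabla\tilde v\in Q$ that solves $\sum_i\tilde a_i(\partial_i\tilde v)\partial_{ii}\tilde v=0$ with coefficients of the form \eqref{family}.

Let $T$ be smooth, bounded and nondecreasing, with $T(t)=t$ for $|t|\le2L$. For $0<\eps\le1$, choose $F_\eps$ with $DF_\eps(0)=0$ and
\[
D^2F_\eps(\xi)=\operatorname{diag}\Big((p_i-1)\big(\eps^2+T(\xi_i)^2\big)^{\frac{p_i-2}2}\Big).
\]
Lemma \ref{lem-app} applies with $q=\max p_i$. It therefore suffices to bound $[\nabla v]_{C^\alpha(B_{1/2})}$, independently of $\eps$, for smooth $v$ satisfying
\[
\sum_i(p_i-1)\big(\eps^2+(\partial_iv)^2\big)^{\frac{p_i-2}2}\partial_{ii}v=0,\qquad|\partial_iv|\le2L\quad\mbox{in }B_{3/4}.
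\]

Fix $x_0\in B_{1/2}$ and let $\eta=\nabla v(x_0)$. For $E>0$, define $d_i=d_i(E)>0$ by
\[
(p_i-1)(\eps+|\eta_i|+d_i)^{p_i-2}d_i^2=E.
\]
Then $d_i$ is increasing, $d_i(E)\le E^{1/p_i}$, and $d_i(E/4)\ge d_i(E)/2$. Call a pair $(E,h)$ \emph{admissible} if the box
\[
\{x:|x_i-x_{0,i}|<h/d_i(E)\mbox{ for all }i\}
\]
lies in $B_{3/4}$ and $|\partial_iv-\eta_i|\le d_i(E)$ there for all $i$. For such a pair, put
\[
\tilde v(y)=\frac{v(x)-\eta\cdot x}{h},\qquad x_i=x_{0,i}+\frac{hy_i}{d_i}.
\]
Then $\partial_i\tilde v=(\partial_iv-\eta_i)/d_i\in[-1,1]$ on $(-1,1)^n$. Dividing the equation by $E/h$, we see that $\tilde v$ solves an equation with coefficients \eqref{family}, where
\[
(c_0,c_1,c_2)=\frac{(\eps,\eta_i,d_i)}{\eps+|\eta_i|+d_i}.
\]
By \eqref{half}, the pair $(E/4,\tau h/2)$ is admissible.

Choose $E_0$, depending only on $L$ and the $p_i$, such that $d_i(E_0)\ge4L$ for all $i$. Then $(E_0,L/\sqrt n)$ is admissible. By induction,
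\[
|\nabla v(x)-\nabla v(x_0)|\le C4^{-k/q}\qquad\mbox{when }|x-x_0|\le c(\tau/2)^k.
\]
This proves the theorem with $\alpha=\log4/(q\log(2/\tau))$. \qed

\subsection{Proofs of Theorems \ref{thm-cont} and \ref{thm-smooth}}
\begin{proof}[Proof of Theorem \ref{thm-cont}]
Take $\alpha$ from Theorem \ref{thm-hol} and set
\[
\gamma=\min\Big\{\kappa,\frac\alpha{n+\alpha p}\Big\}<\frac1p.
\]
The hypotheses of (ii) imply those of (i). Since ${\bf P}_\kappa^R\le C({\bf P}_\gamma^{2R})^{\kappa/\gamma}$, Theorem \ref{thm-pot} shows that $u$ is locally Lipschitz.

Fix $\Omega'\Subset\Omega$. After multiplying $u$ by a small constant, \eqref{small} holds around every $x\in\Omega'$ for all small $R$. We use the construction of Subsection \ref{sub-proof}, centered at a Lebesgue point $x\in\Omega'$. By hypothesis,
\[
\vartheta(R):=\sup_{x\in\Omega'}\sum_{j\ge0}\eps_j^\gamma\to0\qquad\mbox{as }R\to0.
\]

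For the present norms, the left side of \eqref{mono} is at least $c|\xi-\xi'|^p$. Moreover, $u$ oscillates by at most $Cr_j$ on $B_{r_j}(x)$. The proof of \eqref{chain} therefore gives
\begin{equation}\label{chain2}
\fint_{B_{r_j/8}(x)}\big(|\nabla v_{j+1}-\nabla v_j|^p+|\nabla u-\nabla v_j|^p\big)\le C\eps_j.
\end{equation}
A diagonal change of variables turns the equation of $v_j$ into \eqref{ortho}. By \eqref{lip} and Theorem \ref{thm-hol}, $[\nabla v_j]_{C^\alpha(B_{r_j/8}(x))}\le Cr_j^{-\alpha}$. Averaging over $B_{tr_j}(x)$, we get
\[
|\nabla v_{j+1}(x)-\nabla v_j(x)|\le C\inf_{0<t\le1/32}\big(t^\alpha+t^{-n/p}\eps_j^{1/p}\big)\le C\eps_j^\gamma.
\]
The same averaging, applied to $\nabla u-\nabla v_j$, shows that $\nabla v_j(x)\to\nabla u(x)$. Hence $|\nabla u(x)-\nabla v_0(x)|\le C\vartheta(R)$. With \eqref{chain2} for $j=0$, this yields
\[
\fint_{B_\rho(x)}|\nabla u-\nabla u(x)|\le C(\rho/R)^\alpha+C(R/\rho)^{n/p}\vartheta(R)\qquad(\rho\le R/8).
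\]
Consequently, for Lebesgue points $x,y\in\Omega'$ with $\rho=|x-y|\le R/16$,
\[
|\nabla u(x)-\nabla u(y)|\le C(\rho/R)^\alpha+C(R/\rho)^{n/p}\vartheta(R).
\]
For (i), take $R=K\rho$, let $\rho\to0$, and then let $K\to\infty$. For (ii), we have $\vartheta(R)\le CR^{\beta\gamma}$, and we take $R=\rho^{1-t}$ with $t>0$ small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-smooth}]
By \eqref{lip} and scaling, we may assume that $u$ is defined in $B_1$ with $|\nabla u|\le1/2$. It suffices to prove that $\osc_{B_r}\nabla u\to0$ as $r\to0$.

Choose $\lambda$ with $H(\xi)\le\lambda|\xi|$. Let $\phi\in C^1$ equal $t^p/p$ for $0\le t\le3\sqrt n\lambda$ and be affine for larger $t$. Put
\[
\tilde F(\xi)=\phi(H(\xi))+(|\xi|-2\sqrt n)_+^2.
\]
This function equals $F$ near $Q$, and its Hessian is bounded because $p\ge2$. It has the monotonicity of $F$ in $B_{3\sqrt n}$, and its Hessian is bounded below outside that ball. Splitting a segment into at most three pieces, we see that $\tilde F$ satisfies \eqref{glob}.

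Let $F_\eps$ be a mollification of $\tilde F$ plus $\eps|\xi|^2$. By Lemma \ref{lem-app}, $v_\eps$ is an $F_\eps$-solution in $B_{3/4}$ for small $\eps$, and $\nabla v_\eps\to\nabla u$ in $L^2$. Suppose that $\osc_{B_r}\nabla u\ge2\delta>0$ for all $r$. Then we can choose $\eps_m\to0$ with $\osc_{B_{\tau_m/2}}\nabla v_{\eps_m}\ge\delta$. This contradicts Proposition \ref{prop-osc}(b), applied in $B_{1/2}$.
\end{proof}

\section{Failure of the Riesz potential estimate}\label{sec-ex}
\begin{proof}[Proof of Theorem \ref{thm-ex}]
Write $x=(x_1,x')$. Choose $\phi\in C_c^\infty(-1,1)$ with $\phi(t)=t$ for $|t|\le\frac12$, and $\chi\in C_c^\infty((-1,1)^{n-1})$ with $\chi=1$ on $[-\frac12,\frac12]^{n-1}$. Let $\varphi(y)=\phi(y_1)\chi(y')$. For $j\ge j_0$, with $j_0$ large, set
\[
\delta_j=\frac1{j\log j},\qquad
\rho_j=\begin{cases}\delta_j^{1-2/p}&\mbox{in case (i)},\\4\|\nabla\varphi\|_\infty\delta_j&\mbox{in case (ii)}.\end{cases}
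\]
Starting from $b_{j_0}=\ell_{j_0}=1$, define $b_{j+1}=(1+\delta_j)b_j$ and $\ell_{j+1}=\rho_j\ell_j/2$. Then $b_j\to\infty$ and $b_j\le C\log j$. The boxes
\[
Q_j=(-\ell_j,\ell_j)\times(-\rho_j\ell_j,\rho_j\ell_j)^{n-1}
\]
satisfy $Q_{j+1}\subset\frac12Q_j$. Consider the smooth functions
\[
u_J(x)=x_1+\sum_{j_0\le j<J}b_j\delta_j\ell_j\,\varphi\Big(\frac{x_1}{\ell_j},\frac{x'}{\rho_j\ell_j}\Big).
\]
By induction, $u_{j+1}=b_{j+1}x_1$ on $\frac12Q_j$. Thus $|\nabla u_J(0)|=b_J\to\infty$, while $u_J$ converges in $W^{1,p}(B_1)$.

The function $u_J$ solves \eqref{main} with datum $\sum_{j<J}f_j$, where $f_j$ is supported in $Q_j\setminus\frac12Q_j$ and
\[
|f_j|\le Cb_j^{p-1}\delta_j/\ell_j.
\]
Indeed, $\partial_1u_{j+1}\approx b_j$ on $Q_j$, so the term $\partial_1\big((\partial_1u_{j+1})^{p-1}\big)$ has this size. In case (i), each of the other terms is at most $Cb_j^{p-1}\delta_j^{p-1}\rho_j^{-p}/\ell_j$, which is the same bound. In case (ii), $|\partial_iu_{j+1}|\le b_j/4<\partial_1u_{j+1}$ for $i\ge2$, so there are no other terms. In that case $f_j$ also vanishes for $|x_1|<\ell_j/2$.

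In case (i), the ratio $t^{1-n}\int_{B_t}|f_j|$ vanishes for $t<\rho_j\ell_j/2$, and is otherwise at most $Cb_j^{p-1}\delta_j\rho_j\min\{1,\ell_j/t\}$. Therefore
\[
{\bf P}^1_\gamma(|f_j|)(0)\le C\big(b_j^{p-1}\delta_j^{2-2/p}\big)^\gamma\log j.
\]
In case (ii), the ratio vanishes for $t<\ell_j/2$, and $\int|f_j|\le Cb_j^{p-1}\delta_j^n\ell_j^{n-1}$. Therefore
\[
{\bf P}^1_\gamma(|f_j|)(0)\le C\big(b_j^{p-1}\delta_j^n\big)^\gamma.
\]
For the stated values of $\gamma$, these bounds are summable in $j$. Since ${\bf P}_\gamma^1$ is subadditive for $\gamma\le1$, the right side of the proposed estimate stays bounded as $J\to\infty$, while its left side diverges.

Finally, in case (i),
\[
\|f_j\|_{L^{n,1}}\le C\|f_j\|_\infty|Q_j|^{1/n}\le Cb_j^{p-1}\delta_j\rho_j^{1-1/n},
\]
which is summable. So $u=\lim u_J$ is a weak solution with datum in $L^{n,1}$. Its gradient has length $b_{j+1}$ on $\frac12Q_j\setminus Q_{j+1}$, and is thus unbounded near the origin.
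\end{proof}

\end{document}
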